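\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\ep}{\epsilon}

\begin{document}

\title[The density of FPP geodesics]{The density of geodesics in first passage percolation, without curvature or exponent hypotheses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study first passage percolation on $\ZZ^d$, $d\geq2$, with iid continuous passage times which have an exponential moment and a distribution function comparable to a power at the bottom of its support. No unproven property of the model is assumed. We determine, up to a factor $n^{o(1)}$, the largest probability that a geodesic with direction $\theta$ visits a given site at distance $n$ or more from its endpoints. It is the reciprocal of the cross section of the region through which a detour costs less than one passage time fluctuation. The same quantity bounds the crossing density of geodesic rays. In particular the midpoint probability and the crossing density are at most $n^{-(d-1)/2+o(1)}$ in almost every direction, and at most $n^{-(d-1)/(d+1)+o(1)}$ in every direction. Alexander obtained bounds of the conjecturally optimal order assuming the existence of a positive fluctuation exponent and uniform curvature of the limit shape.
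\end{abstract}

\maketitle

\section{Introduction and statement of main results}

Long geodesics in first passage percolation (FPP) are expected to gather on a sparse network. If geodesics of length $n$ wander a distance $n^\xi$, then the strands of this network should be $n^\xi$ apart, so that their density is $n^{-(d-1)\xi}$. Our aim is to prove a form of this prediction in all dimensions, using hypotheses on the passage time distribution only.

The simplest question of this kind is the midpoint problem of Benjamini, Kalai and Schramm \cite{BKS}: does the probability that the geodesic from $-v$ to $v$ visits $0$ tend to $0$? The closest earlier results are these.
\begin{itemize}
\item[(i)] For $d=2$ the answer is yes, by Ahlberg and Hoffman \cite{AH}, following a conditional result in \cite{DH}. Dembin, Elboim and Peled \cite{DEP1} found a power rate when the limit shape has enough extreme points. The absence of planar bigeodesics was recently announced in \cite{O}.
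\item[(ii)] For general $d$, Dembin, Elboim and Peled \cite{DEP2} bounded the \emph{number} of bonds which a geodesic visits with at least a given probability. Their bound corresponds to the inequality $\xi\geq1/(d+1)$ of Licea, Newman and Piza \cite{LNP}. It does not control any specified bond.
\item[(iii)] For general $d$, Alexander \cite{Al23} bounded the midpoint probability and the crossing density of rays with a fixed direction by $n^{-(d-1)\xi+o(1)}$, and the crossing density for a cone of directions by $n^{-(d-1)\chi+o(1)}$. Here $\xi=(1+\chi)/2$. He assumed that two definitions of the fluctuation exponent give the same $\chi\in(0,1)$ (his A2), and that the curvature of the limit shape is bounded above and below (his A3). These hypotheses are unverified.
\item[(iv)] For rotationally invariant continuum models, where curvature is automatic, multiscale fluctuation estimates are developed in \cite{BSS}, \cite{AB}.
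\end{itemize}
We remove both A2 and A3 from the bounds in (iii), and show that the result for a fixed direction is sharp.

Let $\{\tau_e\}$ be iid nonnegative passage times on the bonds of $\ZZ^d$, with law $\nu$, and let $a$ be the infimum of the support of $\nu$. We assume the following throughout.

\medskip\noindent{\bf A1. Continuity and moments.} $\nu$ has no atoms, and $Ee^{\lambda\tau_e}<\infty$ for some $\lambda>0$.

\smallskip\noindent{\bf B. Lower edge.} For some $\alpha>0$, the ratio $P(\tau_e\leq a+t)/t^\alpha$ is bounded away from $0$ and $\infty$ for $0<t\leq1$.

\medskip\noindent A1 is the distributional assumption of \cite{Al23}. Exponential, uniform and Gamma laws satisfy both assumptions, and no density is required.

Write $T(x,y)$ for the passage time and $\Gamma_{xy}$ for the a.s.~unique geodesic between sites $x,y$. For $x\in\RR^d$ let $[x]$ be a nearest site. The limit shape is the unit ball of the norm $g(x)=\lim_k ET(0,[kx])/k$, and $ET(0,x)\geq g(x)$ for sites $x$. A linear functional $b\leq g$ is \emph{tangent at} $x\neq0$ if $b(x)=g(x)$. A direction $\theta\in S^{d-1}$ is \emph{exposed} if some $b$ is tangent at $\theta$ and at no other unit vector. A \emph{$\theta$--ray} is a semi-infinite geodesic with asymptotic direction $\theta$.

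Fix $b$ tangent at $\theta$, and consider the $\theta$--rays which have only their first site in $\{b\leq0\}$. As in \cite{Al23}, the \emph{mean crossing density} $\bar\rho_\theta(n)$ is the upper mean density, per unit $(d-1)$--volume, of the sites at which these rays first enter $\{b\geq n\}$. The \emph{combined} density $\bar\rho_J(n)$ counts rays with any direction in a cone $J$ around $\theta$.

Since exponents are not known to exist, we use the fluctuations themselves. Let
\begin{gather*}
\sigma_\theta(n)=1+\big\|T(0,[n\theta])-g(n\theta)\big\|_{L^2},\\
\mL_{n\theta}(u)=\{z\in\RR^d: g(z)+g(n\theta-z)\leq g(n\theta)+u\},\qquad
V_\theta(n)=\frac1n\big|\mL_{n\theta}(\sigma_\theta(n))\big|,
\end{gather*}
where $|\cdot|$ applied to a set denotes volume. Conjecturally $\sigma_\theta(n)\approx n^\chi$ and $V_\theta(n)\approx n^{(d-1)\xi}$.

\begin{theorem}\label{main}
Let $d\geq2$ and assume A1 and B. The following hold as $n\to\infty$, uniformly in $\theta\in S^{d-1}$.
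\begin{itemize}
\item[(i)] Taking the supremum over sites with $|u|,|v|\geq n$ and $v-u=[t\theta]$ for some $t>0$,
\[ \sup_{u,v}P(0\in\Gamma_{uv})=\frac{n^{o(1)}}{V_\theta(n)}. \]
\item[(ii)] We have $\bar\rho_\theta(n)\leq n^{o(1)}/V_\theta(n)$, and
\begin{equation}\label{raybd}
P(0\text{ lies on a $\theta$--ray which starts at distance at least }n)\leq\frac{n^{o(1)}}{V_\theta(n)}.
\end{equation}
Almost surely, for all exposed $\theta$ there is a $\theta$--ray from every site. For exposed $\theta$, \eqref{raybd} is an equality.
\item[(iii)] The combined density $\bar\rho_J(n)$, and the probability that $0\in\Gamma_{uv}$ for some $u,v$ with $|u|,|v|\geq n$, are both at most $n^{o(1)}\big(\inf_{\theta'}\sigma_{\theta'}(n)\big)^{-(d-1)}$.
\end{itemize}
\end{theorem}

The next result makes the rates explicit.

\begin{theorem}\label{explicit}
Assume A1 and B. Then $V_\theta(n)\geq n^{(d-1)/(d+1)-o(1)}$, uniformly in $\theta$. If for some $b$ tangent at $\theta$ and some $C_\theta$ we have
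\begin{equation}\label{onesided}
g(\theta+z)\leq g(\theta)+b(z)+C_\theta|z|^2\quad\text{for all }z\in\RR^d,
\end{equation}
then $V_\theta(n)\geq c_\theta(n\sigma_\theta(n))^{(d-1)/2}$. Almost every $\theta$ satisfies \eqref{onesided}. Consequently $P(0\in\Gamma_{uv})$, for $u,v$ as in Theorem \ref{main}(i), and $\bar\rho_\theta(n)$ are at most
\[ n^{-(d-1)/2+o(1)}\ \text{ for almost every }\theta,\qquad n^{-(d-1)/(d+1)+o(1)}\ \text{ for every }\theta. \]
\end{theorem}

\begin{remark}
The quantity $\sigma_\theta(n)$ exceeds the standard deviation of $T(0,[n\theta])$. Suppose the latter is at least $n^{\chi-o(1)}$ uniformly in $\theta$, which is part of the way A2 is used in \cite{Al23}. Then Theorem \ref{main}(iii) gives the bound $n^{-(d-1)\chi+o(1)}$ with no curvature assumption. The bounds $n^{-(d-1)\xi+o(1)}$ follow from \eqref{onesided} alone, which is one half of A3 in a single direction. Thus for laws satisfying B, these bounds of \cite{Al23} are special cases of ours.
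\end{remark}

\begin{remark}
Assumption B does not appear in \cite{Al23}. It is used only in Lemma \ref{extrap}, and we have not been able to remove it. We also leave open whether the exponent $(d-1)/2$ is valid in every direction. Part (iii) has content only when fluctuations grow like a power, and we make no unconditional claim about bigeodesics.
\end{remark}

Constants $c,C$ may change from line to line. They depend on $d,\nu$ and on any small parameters that have been fixed, but not on $n$, $\theta$ or $b$. We always take $n$ sufficiently large.

\section{Outline of the paper and proof sketches}

We fix a tangent functional $b$ and subtract it from all passage times. Let $s(\ell)$ be the amount of time which a path of length $\ell$ can save, relative to $b$, with probability polynomial in $n$. In section \ref{geom} we show that this lower tail scale controls both tails and grows at most like $\sqrt\ell$. In place of the boxes used under a curvature assumption we use convex bodies cut out by $g$ itself. Their covering numbers are bounded for every norm.

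Section \ref{growth} supplies the substitute for $\chi>0$: the function $s$ cannot stay of the same order over a polynomial range of scales. If it did, the time saved along a long geodesic would be a bounded function, in suitable units. A bounded function has few locations which look like a jump on many scales. We get a contradiction by creating such a jump at a typical location, at a small cost in probability, without moving the rest of the geodesic.

Section \ref{crowd} shows that typical passage times between small cells are noticeably slower than segments of long geodesics. The BK inequality then rules out crowds of geodesics. This last mechanism is due to Basu, Hoffman and Sly \cite{BHS}, in an integrable planar model. The reduction of density bounds to crowding, and the treatment of overlaps according to whether some site is heavily used, follow \cite{Al23}.

It follows that a geodesic spreads over all of the convex body available to it, and this constrains the limit shape. In section \ref{straight} we use that constraint in place of curvature in a version of Newman's straightness argument \cite{N}. Section \ref{final} completes the proofs. Two lemmas are proved in the appendix.

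\section{Geometry and the cost of bad geodesic behavior}\label{geom}

\subsection{Basic estimates}
We use the Harris inequality, and the BK inequality \cite{BK} in the following form. A \emph{certificate} is a finite set of bonds with an upper bound on the sum of their passage times. If each $A_i$ says that one of countably many certificates is valid, then $A_1,\dots,A_k$ occur with disjoint certificates with probability at most $\prod P(A_i)$.

Call a bond \emph{heavy} if $\tau_e>a+2\eta$. By counting paths, we can fix $\eta>0$ so small that
\begin{equation}\label{heavy}
P(\text{some self-avoiding $k$--bond path from $0$ has fewer than $k/2$ heavy bonds})\leq e^{-20dk}.
\end{equation}

\begin{lemma}\label{halving}
For all sites $x$, $P(T(0,x)\leq g(x)+C)\geq(2+|x|)^{-C}$.
\end{lemma}

\begin{lemma}\label{extrap}
There are $\beta_0,c,C>0$ such that for every site $x$, the function $\Phi(t)=t^{-1}\log Ee^{-tT(0,x)}$, with $\Phi(0)=-ET(0,x)$, satisfies
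\[ 0\leq\Phi'(t)\leq\frac C\beta\big(\Phi(\beta)-\Phi(t)\big)\qquad\text{for }0<\beta\leq\beta_0,\ |t|\leq c\beta. \]
\end{lemma}

Lemma \ref{halving} is in the spirit of Alexander's power-law corrections \cite{Al01}, and its proof uses Burago's device of halving a curve \cite{Bu}. Lemma \ref{extrap} is a rough non-Gaussian analog of Chen's convexity theorem \cite{Ch} for convex functions of Gaussian vectors.

\subsection{The fluctuation scale}
From now on $b$ denotes a functional tangent at some point $y_b$ with $g(y_b)=1$. We call $b(x)$ the \emph{level} of $x$, and put
\[ N(x)=N_b(x)=g(x)-b(x)\geq0,\qquad S(x,y)=T(x,y)-b(y-x). \]
The \emph{excess} of a path from $x$ to $y$ is its passage time minus $b(y-x)$. It is additive along paths, and each bond contributes at least $-C$. For $\log n\leq\ell\leq n$ let
\begin{align*}
s(\ell)&=\min\{s\geq\log n: P(S(0,x)<-s)\leq n^{-5d}\text{ for all sites with }|x|\leq\ell\},\\
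D(\ell)&=\{x\in\RR^d:|x|\leq\ell,\ N(x)\leq s(\ell)\}.
\end{align*}
Both depend on $b$ and $n$. When these vary, we write $s_b(n)$ and $D_b(n)$ for the values at $\ell=n$. The functions $s(\cdot)$ and $s_b(\cdot)$ are nondecreasing. The set $D(\ell)$ is convex and contains a ball of radius $c\log n$ about $0$, so for $A\geq1$ the number of sites in $AD(\ell)$ is comparable to its volume.

Let $q_n(z)$ be the least $q$ with $P(|T(0,z)-g(z)|>q)\leq n^{-20d}$. Let $G=G_n$ be the event that geodesics exist and are unique, and that for all sites with $|x|,|y|\leq n^{4/3}$:
\begin{itemize}
\item $|T(x,y)-g(y-x)|\leq q_n(y-x)$;
\item every self-avoiding path from $x$ with $k\geq\log n$ bonds has at least $k/2$ heavy bonds.
\end{itemize}
Then $P(G^c)\leq n^{-10d}$, and $G$ does not depend on $b$.

\begin{proposition}\label{conc}
On $G$, if $|x|,|y|\leq n^{4/3}$, $1\leq K\leq n^{3/4}$ and $|y-x|\leq K^2\ell$, then
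\begin{equation}\label{twosided}
|S(x,y)-N(y-x)|=|T(x,y)-g(y-x)|\leq\frac{N(y-x)}K+CKs(\ell).
\end{equation}
\end{proposition}

\begin{proof}
Let $z=y-x$, $S=S(0,z)$ and $s=s(\ell)$. We must bound $q_n(z)$. First we claim that
\begin{equation}\label{lowertail}
P(S<-CAs)\leq n^{-A}\qquad\text{for }K^2\leq A\leq n^2.
\end{equation}
By \eqref{heavy}, outside an event of probability $n^{-2A}$, if $S<0$ then $\Gamma_{0z}$ has at most $C'A\ell$ bonds. Cut it into pieces, ending a piece once it has $\lfloor\ell\rfloor$ bonds or excess below $-s$. Every piece has excess at least $-2s$. So if $C$ is large, at least $\lceil A\rceil$ pieces have excess below $-s$. The probability that some path with excess below $-s$ and displacement at most $\ell$ starts within $C'n^3$ of $0$ is $O(n^{4d}n^{-5d})$. The BK inequality gives \eqref{lowertail}.

Let $\Psi(t)=t^{-1}\log Ee^{-tS}$, which differs from $\Phi$ by a constant, and $\beta=c_1(\log n)/s$ with $c_1$ small. Since $S\geq-Cn^{4/3}$, \eqref{lowertail} gives $\Psi(\beta)\leq CK^2s$. Let $t=\beta/C_1K$ with $C_1$ large. Lemma \ref{halving} and Jensen's inequality give
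\[ \Psi(t)\geq-N(z)-CC_1Ks,\qquad \Psi(-t)\leq-ES\leq-N(z). \]
Integrating Lemma \ref{extrap} over $[-t,t]$ bounds $\Psi(t)-\Psi(-t)$ by $(2C/C_1K)(\Psi(\beta)-\Psi(-t))$. Hence, fixing $C_1$ large enough,
\[ \Psi(t)-\Psi(-t)\leq\frac{4C}{C_1K}\big(\Psi(\beta)-\Psi(t)\big)\leq\frac{N(z)}K+CKs. \]
So both $\Psi(\pm t)$ are within $N(z)/K+CKs$ of $-N(z)$. By Markov's inequality, $S$ lies in $[-\Psi(t)-u,-\Psi(-t)+u]$ with probability at least $1-2e^{-tu}$. Take $u=21d(\log n)/t\leq CKs$.
\end{proof}

By \eqref{twosided} we have $S(x,y)\geq-CKs(\ell)$ on $G$. As $s(\log n)\leq C\log n$, it follows that for $\ell\leq\ell'\leq n\leq n'\leq n^{4/3}$,
\begin{equation}\label{sqrt}
s(\ell')\leq C\sqrt{\ell'/\ell}\;s(\ell),\qquad s(\ell)\leq C\sqrt{\ell\log n},\qquad s_b(n')\leq C\sqrt{n'/n}\;s_b(n).
\end{equation}

\begin{lemma}\label{confine}
Let $1\leq A\leq n^{1/4}$, $|x|\leq n^{5/4}$ and $|y-x|\leq A\ell$. On $G$, if either $N(y-x)$ or $S(x,y)$ is at most $As(\ell)$, then $\Gamma_{xy}$ has at most $CA\ell$ bonds, and whenever $u$ precedes $v$ on it,
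\[ N(v-u)+|S(u,v)|\leq CAs(\ell),\qquad b(v-u)\geq c|v-u|-CAs(\ell). \]
In particular $v-u\in CAD(\ell)$, and the level never backtracks by more than $CAs(\ell)$.
\end{lemma}

\begin{proof}
Taking $K=C\sqrt A$ in \eqref{twosided} gives $|S-N|\leq N/2+CAs(\ell)$ for pairs at distance at most $CA\ell$. Thus $S(x,y)\leq CAs(\ell)$ and $T(x,y)\leq CA\ell$, which bounds the number of bonds. Then $S(u,v)=S(x,y)-S(x,u)-S(v,y)\leq CAs(\ell)$, and this bounds $N(v-u)$. Finally use $b=g-N$.
\end{proof}

\subsection{Cells and shortcuts}
Fix a scale $\ell_0$, and let $o$ be the centroid of $D_0=D(\ell_0)$. An \emph{$\ell_0$--cell} is a translate $\mC=z+\Lambda$ of the symmetric body $\Lambda=(D_0-o)\cap(o-D_0)$. Its \emph{anchors} are the sites $\mC^\pm=[z\pm o]$. If $u\in\mC$, then $u-(z-o)$ and $(z+o)-u$ both lie in $D_0$. So on $G$, for cells within $n^{5/4}$ of $0$,
\begin{equation}\label{anchor}
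S(\mC_1^-,\mC_2^+)\leq S(u,v)+Cs(\ell_0)\qquad\text{for all sites }u\in\mC_1,\ v\in\mC_2.
\end{equation}
The standard inclusion $o-D_0\subset d(D_0-o)$ gives $D_0-D_0\subset2d\Lambda$. By \eqref{sqrt}, $D(\ell)\subset C(\ell/\ell_0)D_0$ for $\ell\geq\ell_0$. The usual packing argument therefore shows that for $A\geq1$,
\begin{equation}\label{cover}
A(D(\ell)-D(\ell))\text{ can be covered by }(CA\ell/\ell_0)^d\text{ cells.}
\end{equation}

\begin{lemma}\label{shortcut}
For $0<\ep<1$ there is $c_\ep>0$ as follows. Suppose $\ell_0\leq\ell\leq\ell_0n^\ep$ and $s(\ell_0)\leq c_\ep s(\ell)$, and let $Y=\ep s(\ell)/30d$. There is a site $w\in CD(\ell)$ such that, with probability at least $n^{-3d\ep}$, some path from $0$ to $w$ has excess at most $-Y$ and all its levels in $[-Cs(\ell),b(w)+Cs(\ell)]$.
\end{lemma}

When the translate of this event by a site $p$ occurs, we say there is a \emph{shortcut at} $p$.

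\begin{proof}
By minimality of $s(\ell)$, some $|x|\leq\ell$ has $P(S(0,x)<-s(\ell)/2)>n^{-5d}$. When this event and $G$ occur, $\Gamma_{0x}$ lies in $CD(\ell)$. Cutting it greedily gives $k=\lceil6d/\ep\rceil$ disjoint pieces, each with excess at most $-s(\ell)/4k$. By the BK inequality, one such path exists in $CD(\ell)$ with probability at least $n^{-6d/k}\geq n^{-\ep}$. By \eqref{cover}, its endpoints lie in one of $Cn^{2d\ep}$ pairs of cells. By \eqref{anchor}, for one of these pairs $w=\mC_2^+-\mC_1^-$ satisfies $P(S(0,w)\leq-Y)\geq2n^{-3d\ep}$. Since $|w|\leq C\ell$, Lemma \ref{confine} gives the remaining assertions.
\end{proof}

\section{Growth of the fluctuation scale}\label{growth}

\begin{proposition}\label{grow}
Let $0<\delta<1/4$. Then $s(mn^{-\delta})/s(m)\to0$ as $n\to\infty$, uniformly in $b$ and in $m\in[n^{1/2},n]$.
\end{proposition}

The proof opposes rigidity to tolerance, to borrow terms from Ghosh and Peres \cite{GP}. The rigidity is deterministic. For $f:\{0,\dots,3\cdot2^J\}\to\RR$ and an integer $i\in[2^J,2^{J+1}]$, let
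\[ M_j^-(i)=\max_{i-2^j<k\leq i}\lfloor f(k)\rfloor,\qquad M_j^+(i)=\max_{i<k\leq i+2^j}\lfloor f(k)\rfloor,\qquad0\leq j\leq J. \]
Call $i$ a \emph{step} of $f$ if $M_j^-(i)\neq M_j^+(i)$ for at least $J/2$ values of $j$. If $f'-f$ vanishes up to $i$ and equals a constant of magnitude at least $2$ after $i$, then $i$ is a step of $f$ or of $f'$.

\begin{lemma}\label{rigid}
If $|f|\leq Q$ for an integer $Q$, then $f$ has at most $(2J+4)^{4Q+2}2^{J/2}$ steps.
\end{lemma}

\begin{proof}
The \emph{type} of $i$ is the pair of nondecreasing sequences $(M_j^\pm(i))_j$. There are at most $(J+2)^{4Q+2}$ types. Fix the type of a step. For at least $J/2-4Q-1$ values $j<J$ we have
$M_{j+1}^-=M_j^-\neq M_j^+=M_{j+1}^+$.
For such $j$, no two points $i<i'$ of this type satisfy $2^j\leq i'-i\leq2^{j+1}$. Indeed, this would give both $M_j^+(i)\leq M_{j+1}^-(i')$ and $M_j^-(i')\leq M_{j+1}^+(i)$.

Let $k_j$ be the largest number of points of this type in a closed interval of length $2^j$. Then $k_0\leq2$, $k_{j+1}\leq2k_j$ for all $j$, and $k_{j+1}=k_j$ for the values of $j$ just found. So $k_J\leq2^{J/2+4Q+2}$.
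\end{proof}

\begin{proof}[Proof of Proposition \ref{grow}]
Suppose $s(mn^{-\delta})\geq cs(m)$ along a sequence of triples $(n,b,m)$ with $n\to\infty$. Write $s=s(m)$. In this proof we pass freely to subsequences, and constants may depend on the sequence.

Let $h=mn^{-\delta/2}$, and let $J$ be maximal with $12\cdot2^Jh\leq m$. A \emph{target} is a site $X\in CD(m)$ with $b(X)\geq m/2$. Let $z_j$ be the first site of $\Gamma_{0X}$ with level at least $jh$, and define the \emph{profile} $f(j)=S(0,z_j)$ for $j\leq3\cdot2^J$. On $G$, Lemma \ref{confine} shows that $|f|\leq Cs$ and that $\Gamma_{0X}$ backtracks by at most $Cs$.

Suppose we are given $y\geq cs$ and a bounded number of targets. By Lemma \ref{rigid}, on $G$ the steps of $2f/y$ form a fraction at most $n^{-\delta/4+o(1)}$ of $[2^J,2^{J+1}]$. Call a configuration \emph{regular}, for a target and an index $i$, if it lies in $G$ and $i$ is not a step of $2f/y$. We can then fix a deterministic $i$ such that, for each target, the configuration is irregular with probability at most $n^{-\delta/5}$. It suffices to contradict the following fact.
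\begin{equation}\label{nojump}
\parbox{0.85\textwidth}{For a given target, the profiles of two regular configurations cannot agree up to $i$ and differ by a constant of magnitude at least $y$ after $i$.}
\end{equation}

\emph{Step 1. The case $s\leq C\log n$.} Let $X=[my_b]$, $k=\lfloor\ep\log n\rfloor$ with $\ep$ small, and $y=\eta k$. On $G$, take the first $k$ heavy bonds of $\Gamma_{0X}$ after $z_i$. They are among the first $\lceil\log n\rceil$ bonds after $z_i$, so they precede $z_{i+1}$. Replace their times by independent samples from $\nu$ conditioned on $[a,a+\eta]$. The geodesic is unchanged, and the profile drops by at least $y$ after $i$. Since the new configuration determines the geodesic, its law has density at most
\[ \binom{\lceil\log n\rceil}{k}\,\nu([a,a+\eta])^{-k}\leq n^{\delta/10} \]
with respect to $P$, if $\ep$ is small. So with positive probability both configurations are regular, contradicting \eqref{nojump}.

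\emph{Step 2. Inserting shortcuts.} We may now assume $s/\log n\to\infty$. Let $\ep=\delta/4000d$ and $r=\lceil n^{4d\ep}\rceil$. Consider the boundedly many scales $\max(mn^{-\delta-j\ep},\log n)$, $j\geq0$. We may assume $s(\cdot)/s$ converges at each of them. The first limit is positive and the last is $0$. So there are scales with
\[ \ell_0\leq\ell\leq\ell_0n^\ep,\qquad\ell\leq mn^{-\delta},\qquad s(\ell)\geq cs,\qquad s(\ell_0)=o(s). \]
By \eqref{sqrt} these properties persist if we replace $\ell_0$ by its maximum with $s^{3/2}(\log n)^{-1/2}$. Hence we may also assume $s=o(\ell_0)$. Taking $K=(s/s(\ell_0))^{1/2}$ in \eqref{twosided}, we have on $G$
\begin{equation}\label{small}
|T(x,x')-g(x'-x)|=o(s)\quad\text{if }|x|\leq Cm,\ |x'-x|\leq C\ell_0,\ N(x'-x)\leq Cs.
\end{equation}

Take $w$ and $Y\geq cs$ from Lemma \ref{shortcut}. Let $u=[\ell_0y_b]$ and $v=w+2u$, so that $\ell_0\leq b(v)\leq C\ell$. Our targets are $X_k=[my_b]+kv$ for $0\leq k\leq k_0$. Put $F_k=S(0,X_k)$. On $G$ we have $F_0\leq C_2s$ and $F_k\geq-C_2s$, with $C_2$ independent of $k_0$, because $|X_k|\leq Cm$. Fix a constant $k_0>4C_2s/Y$, take $y=Y/8$, and choose $i$ as above.

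Let $t=(i+\frac12)h$. The \emph{window} for $X_k$ consists of the bonds whose midpoints have level in $(t,t+kb(v)]$. Deleting it and translating all higher bonds by $-kv$ produces a full iid configuration $\hat\tau$. Let $P_k$ be the conditional law given $\hat\tau$. By Markov's inequality we can fix one value of $\hat\tau$ such that
\begin{equation}\label{irreg}
P_k(\text{irregular for }X_k)\leq r^{-150}\qquad\text{for all }k\leq k_0.
\end{equation}

A sample of $P_k$ arises from a sample of $P_{k-1}$ by translating the bonds above level $t$ by $v$ and filling the gap independently. Suppose both samples are in $G$. On the old geodesic $\Gamma_{0X_{k-1}}$, let $p$ be the first site with level at least $t-\|b\|$, and $p'$ the last with level at most $t+\|b\|$. Then $|p'-p|\leq Cs$. In the new configuration, follow the old geodesic to $p$, then visit
\[ p+u,\qquad p+u+w,\qquad p+v,\qquad p'+v, \]
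and finish along the translated old geodesic. If there is a shortcut at $p+u$, then \eqref{small} gives $F_k\leq F_{k-1}-Y+o(s)$. Since $s=o(\ell_0)$, this shortcut depends only on the inserted bonds. Therefore, for all $\zeta$,
\[ P_k(F_k\leq\zeta-3Y/4)\geq n^{-3d\ep}P_{k-1}(F_{k-1}\leq\zeta)-2r^{-150}. \]
Let $\zeta_k$ be minimal with $P_k(F_k\leq\zeta_k)\geq r^{-100}$. By the choice of $k_0$, some $k\geq1$ has $\zeta_k>\zeta_{k-1}-Y/2$. Fix this $k$, and for the rest of the proof write $P=P_k$ and $F=F_k$. The events
\[ A=\{F\leq\zeta_{k-1}-3Y/4\},\qquad A'=\{F\leq\zeta_{k-1}-Y/2\} \]
satisfy $r^{-101}\leq P(A)\leq P(A')\leq r^{-100}$. Call an event \emph{negligible} if its probability is $o(P(A))$.

\emph{Step 3. Three parts of the window are each needed for $A'$.} Divide the window by level into layers $1,\dots,L$, with thickness between $\ell_0$ and $2\ell_0$. Then $L<r$. We have
\begin{equation}\label{cont}
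|F(\tau)-F(\tau')|=o(s)\quad\text{if $\tau,\tau'\in G$ differ in only one layer.}
\end{equation}
To see this, replace the part of one geodesic between its first and last visits to the layer by a geodesic of the other configuration, and apply Lemma \ref{confine} and \eqref{small}.

Let $p_j$ be the conditional probability of $A$ given layers $1,\dots,j$. On $A$ we have a.s.~$p_j>0$ and $p_L=1$. For a set $I$ of layers, let $q(I)$ be the conditional probability of $A'$ given the layers outside $I$. If $I\supset(j,j']$, then integrating first over the layers in $(j,j']$ gives, with $0/0=0$,
\[ E[q(I)p_{j'}/p_j]\leq P(A')\leq rP(A). \]
Restrict $I$ to unions of two intervals, so that there are at most $r^6$ choices of $(I,j,j')$. Off a negligible event, for all these choices,
\begin{equation}\label{qbd}
q(I)\,p_{j'}\leq r^8p_j.
\end{equation}
By \eqref{irreg} and \eqref{cont}, on $A$ minus a negligible event we also have $q(\{j\})\geq1/2$ for all $j$. Then \eqref{qbd} gives $p_j\leq r^9p_{j-1}$.

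Let $j_1$ and $j_2$ be the first indices at which $p_j/p_0$ is at least $r^{13}$ and $r^{44}$ respectively. Then $p_{j_1+1}\leq r^{31}p_0$ and $p_{j_2+1}\leq r^{62}p_0\leq r^{-38}$. So $p_j$ grows by a factor at least $r^{13}$ across each of
\[ I_1=(0,j_1],\qquad I_2=(j_1+1,j_2],\qquad I_3=(j_2+1,L]. \]
By \eqref{qbd}, $q(I)\leq r^{-5}$ for every union $I$ of two intervals which contains $I_1$, $I_2$ or $I_3$.

\emph{Step 4. Resampling the middle part.} Let $\tau'$ be an independent copy of $\tau$. For an interval $M$ of layers, let $\tau^M$ equal $\tau'$ on $M$ and $\tau$ elsewhere. We discard three more negligible events.
\begin{itemize}
\item[(a)] Some $\tau^M$, with $M$ possibly empty, is irregular. This is negligible by \eqref{irreg}.
\item[(b)] $\tau\in A$, and for some $M$ we have $q(M)\leq r^{-5}$ and $\tau^M\in A'$. This has probability at most $r^{-3}P(A)$.
\item[(c)] $\tau\in A$, and for some disjoint intervals $U,M$ we have $q(U\cup M)\leq r^{-5}$ and $\tau^M\in A'$, while the geodesics to $X_k$ in $\tau$ and $\tau^M$ share no bond of $U$.
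\end{itemize}
Here $q$ is evaluated at $\tau$. For (c), fix $U,M$ and condition on everything except $\tau_U$. The BK inequality bounds the conditional probability by
\[ P(A\mid\tau_{U^c})\;P(\tau^M\in A'\mid\tau_{U^c},\tau')\;1_{\{q(U\cup M)\leq r^{-5}\}}. \]
Averaging over $\tau'$ turns the middle factor into $q(U\cup M)$. So each of the at most $r^4$ pairs contributes at most $r^{-5}P(A)$.

Take $(\tau,\tau')$ with $\tau\in A$, outside all the negligible events. By (b), $\tau^{I_2}\notin A'$. Resample the layers of $I_2$ one at a time. By \eqref{cont} we reach an interval $M\subset I_2$ with $\tau^M\in A'$ and $F(\tau^M)\geq F(\tau)+Y/8$. By (c), the two geodesics share a bond in $I_1$ and a bond in $I_3$.

A full layer separates $M$ from $I_1$ and from $I_3$, and backtracks are $o(\ell_0)$. So neither geodesic uses $M$ before the first shared bond or after the second. By uniqueness, they coincide before the first and after the second. The window has thickness $o(h)$, so the sites $z_j$ with $j\leq i$ lie on the common initial part, and those with $j>i$ on the common final part. The profiles therefore agree up to $i$ and differ by $F(\tau^M)-F(\tau)\geq y$ after $i$. This contradicts \eqref{nojump}.
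\end{proof}

\section{Crowded geodesics}\label{crowd}

Let $0<\delta\leq1/200$ and $r=\lceil n^\delta\rceil$. Call $z$ a \emph{$\delta$--highway site}, for $b$ and $n$, if $z\in\Gamma_{xy}$ for some sites with
\[ y-x\in rD(n),\qquad n/r\leq|x-z|,\,|y-z|\leq rn. \]

\begin{proposition}\label{highway}
$P(0\text{ is a $\delta$--highway site})\leq r^{70d}\,n/|D(n)|$.
\end{proposition}

Throughout this section let $\ep=\delta/4d$, $\ell=n/r^8$ and $\ell_0=\ell n^{-\ep}$. Proposition \ref{grow} gives $s(\ell_0)=o(s(\ell))$, so Lemma \ref{shortcut} provides $w$ and $Y=cs(\ell)$. By \eqref{sqrt}, $r^{10}s(n)=o(\ell_0)$.

\begin{lemma}\label{chain}
There is $C_3\geq1$ as follows. If $0=x_0,x_1,\dots,x_r$ are sites with $|x_j|\leq r^{10}\ell$ and $b(x_j-x_{j-1})\geq C_3\ell$, then $P(S(0,x_j)>Y/2)\geq r^{-13}$ for some $j$.
\end{lemma}

\begin{proof}
Suppose not. Call a site $p$ \emph{good} if for every $j$ there is a path from $p$ to $p+x_j$ with excess at most $Y/2$ and all levels above $b(p)-\ell_0/2$. By Lemma \ref{confine}, a given site is good with probability at least $1-2r^{-12}$.

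We explore in rounds, starting from $p=0$. In a round, test for shortcuts at $p+x_1,p+x_2,\dots$ in order, and stop at the first success, say at $p+x_j$. The next round starts at $p+x_j+w+[\ell_0y_b]$. If $C_3$ is large, the tests examine disjoint slabs. When a round starts at $p$, all bonds examined so far lie below level $b(p)-\ell_0/2$. So given the earlier tests, $p$ is good with probability at least $1-2r^{-12}$, and a shortcut is found with probability at least $1-\exp(-n^{d\ep})$.

With probability tending to $1$, then, $G$ holds and $r^{11}$ rounds succeed, all starting at good sites. The final site $p$ satisfies $|p|\leq Cr^{21}\ell$ and
\[ S(0,p)\leq r^{11}\big(Y/2-Y+Cs(\ell_0)\big)\leq-cr^{11}s(\ell). \]
But \eqref{twosided} gives $S(0,p)\geq-Cr^{21/2}s(\ell)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{highway}]
By Lemma \ref{chain}, one of the levels $\ell_1=j(C_3+2)\ell$, $1\leq j\leq r$, has the property that
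\begin{equation}\label{slow}
P(S(0,x)>Y/2)\geq r^{-13}\quad\text{for all sites with }|x|\leq r^{10}\ell,\ |b(x)-\ell_1|\leq\ell.
\end{equation}
By \eqref{cover} we can cover $Cr(D(n)-D(n))$ with $r^{11d}$ $\ell_0$--cells. Call a pair of them \emph{matched} if $x=\mC_2^+-\mC_1^-$ satisfies $|x|\leq Cr\ell$ and $|b(x)-\ell_1|\leq\ell$. By \eqref{anchor} and \eqref{slow}, a matched pair is joined by a path of excess at most $Y/3$ with probability at most $1-r^{-13}/2$. By the BK inequality, it is joined by $r^{14}$ bond-disjoint such paths with probability at most $e^{-r/2}$. We work on the event that $G$ holds and no matched pair is joined in this way. Its complement has probability at most $2n^{-10d}$.

Let $k=r^{22d+16}$. We claim that $D(n)$ contains at most $Ck^2rn$ highway sites. Taking expectations then proves the proposition.

A geodesic witnessing a highway site has at most $Crn$ sites. So if the claim fails, we can successively choose highway sites $z_1,\dots,z_{k^2}\in D(n)$, with witnesses $\gamma_1,\dots,\gamma_{k^2}$, such that $z_j\notin\gamma_i$ for $i<j$. By Lemma \ref{confine}, the level rises by at least $cn/r$ along $\gamma_j$ before $z_j$. Cut this part whenever the level first passes a further increment $\ell_1$. This gives at least $cr^6$ consecutive segments, with total excess at most $Crs(n)\leq Cr^5s(\ell)$. One of them has excess at most $Y/4$. Call it the \emph{left segment} of $\gamma_j$, and choose a \emph{right segment} after $z_j$ in the same way. By Lemma \ref{confine}, each segment joins a matched pair of cells.

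For $i<j$, the left segments of $\gamma_i,\gamma_j$ and their right segments cannot both intersect, since uniqueness of geodesics would force $z_j\in\gamma_i$. So if some site lies on $k$ left segments, the corresponding $k$ right segments are disjoint. Otherwise there are $k^2$ left segments, with each site on at most $k$ of them. There are at most $r^{22d}$ pairs of cells. In either case we find a family of segments joining a single matched pair, with each site on at most a fraction $r^{-16}$ of them.

Giving these segments equal weight produces a flow of value $r^{16}$ between the two cells, with at most one unit on each oriented bond. Its cost, measured by excess, is at most $r^{16}Y/4$. A minimum cost flow with integer value and capacities can be chosen integral, and removing cycles does not increase the cost. Hence there are $r^{16}$ bond-disjoint paths between the cells, with average excess at most $Y/4$. By \eqref{twosided}, each has excess at least $-C\sqrt r\,s(\ell)\geq-rY$. So a fraction at least $1/24r$ of them have excess at most $Y/3$. These are more than $r^{14}$ paths, a contradiction.
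\end{proof}

We will twice use the following consequence. Suppose $|x|=1$ and $nx\in D(n)$. Then $\Gamma_{0,[nx]}$ has at least $cn$ sites with $n/3\leq|z|\leq2n/3$, and all of them are highway sites. Since $\delta$ is arbitrary,
\begin{equation}\label{fill}
\parbox{0.85\textwidth}{a deterministic set which contains $\Gamma_{0,[nx]}$ on the event $G$ contains at least $n^{-o(1)}|D(n)|$ sites.}
\end{equation}

\section{Transverse fluctuations without curvature}\label{straight}

The next lemma concerns only the norm $g$. It is a weak form of the engulfing property of sections, familiar from the theory of the Monge--Amp\`ere equation.

\begin{lemma}\label{engulf}
Let $\gamma>0$ and let $t>0$ be sufficiently small, depending on $\gamma$. If $|x|=1$, $|y|\leq1$, and $N_b(x),N_b(y),N_{b'}(x)\leq t$, then $N_{b'}(y)\leq t^{1-\gamma}$.
\end{lemma}

\begin{proof}
Start from $n=1/t$ and double $n$ until $s_b(n)\leq2tn$. Then $s_b(n)\geq tn$, and $n\leq t^{-3}$ by \eqref{sqrt}. Thus $nx$ and $ny$ lie in $D=D_b(n)$. Let $\lambda=b-b'=N_{b'}-N_b$ and $X=[nx]$. On $G$, Lemma \ref{confine} shows that each $z\in\Gamma_{0X}$ lies in $CD$ and satisfies
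\[ N_{b'}(z)\leq N_{b'}(z)+N_{b'}(X-z)=\lambda(X)+N_b(z)+N_b(X-z)\leq Ctn. \]
So $|\lambda(z)|\leq Ctn$. Applying \eqref{fill} and adding unit cubes around the sites, we see that $\{z\in CD:|\lambda(z)|\leq Ctn\}$ has volume at least $n^{-o(1)}|D|$.

A slab occupying a fraction $u$ of the width of a convex body contains at most a fraction $du$ of its volume. Hence $\max_D|\lambda|\leq n^{o(1)}tn$, and $N_{b'}(y)\leq t+|\lambda(y)|\leq n^{o(1)}t$.
\end{proof}

\begin{proposition}\label{local}
Let $0<\delta\leq1/10$. There is an event $G^*_n$ of probability at least $1-2n^{-10d}$ on which the following holds for all $b$ and all sites $u,v$ with $0\in\Gamma_{uv}$ and $N_b(v-u)\leq\log n$. Whenever $x$ precedes $y$ on $\Gamma_{uv}$ and $|x|,|y|\leq n$,
\begin{equation}\label{localbd}
N_b(y-x)\leq n^{3\delta}s_b(n).
\end{equation}
\end{proposition}

\begin{proof}
Let $n_j=n^{(1+\delta)^j}$, $s_j=s_b(n_j)$ and $G_n^*=\bigcap_{j\geq0}G_{n_j}$. We prove the conclusion with $n_j$ in place of $n$, by downward induction on $j$. For the least $j\geq0$ with $|u|,|v|\leq n_{j+1}$, it follows from Lemma \ref{confine} at scale $n_{j+1}$ and \eqref{sqrt}.

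Now let $j$ be smaller, and put $k=n_j^\delta$. Let $|x|,|y|\leq n_j$ and $z=y-x$. Extend $\Gamma_{xy}$ along $\Gamma_{uv}$ toward an endpoint outside the ball of radius $n_{j+1}$, stopping just before the extension leaves that ball. The resulting geodesic has displacement $X$ with $n_{j+1}/2\leq|X|\leq2n_{j+1}$. By induction, $N_b$ is at most $k^{3+3\delta}s_{j+1}$ at each of $X$, $z$ and $X-z$. Passage times add along a geodesic. So if $b'$ is tangent at $X$, then \eqref{twosided} at scale $n_{j+1}$, with $K=k^{3/2}$, gives
\[ N_{b'}(z)\leq g(z)+g(X-z)-g(X)\leq Ck^{3/2+3\delta}s_{j+1}\leq k^2s_{j+1}. \]
Thus $N_{b'}(X/|X|)$, $N_{b'}(z/2n_j)$ and $N_b(X/|X|)$ are all at most $t=2k^{2+3\delta}s_{j+1}/n_j$. This $t$ is small by \eqref{sqrt}, and is at least $1/n_j$. Apply Lemma \ref{engulf} with $b,b'$ interchanged and $\gamma=\delta/10$. With \eqref{sqrt} we get
\[ N_b(z)\leq Ck^{1/10}k^{2+3\delta}s_{j+1}\leq Ck^{2.6+3\delta}s_j\leq k^3s_j.\qedhere \]
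\end{proof}

\section{Crossing density bounds}\label{final}

We first identify $s_b$ and $D_b$ with the quantities in the theorems.

\begin{lemma}\label{ident}
If $b$ is tangent at $\theta$, then
\[ \sigma_\theta(n)\leq Cs_b(n)\leq n^{o(1)}\sigma_\theta(n)\qquad\text{and}\qquad V_\theta(n)=n^{o(1)}|D_b(n)|/n. \]
\end{lemma}

\begin{proof}
The first inequality follows from \eqref{twosided} on $G$, and from $ET(0,[n\theta])^4\leq Cn^4$ off $G$. For the second, use the notation of section \ref{crowd} and apply Lemma \ref{chain} with $x_j=j[n\theta]$. For some $j\leq r$, subadditivity gives
\[ r^{-13}Y/2\leq ES(0,x_j)_+\leq rES(0,[n\theta])_+\leq Cr\sigma_\theta(n). \]
Since $s(n)\leq Cr^4Y$ and $\delta$ is arbitrary, the second inequality follows.

Next, $\mL_{n\theta}(u)=\{z:N(z)+N(n\theta-z)\leq u\}$, so $\mL_{n\theta}(\sigma_\theta(n))\subset CD(n)$. Conversely, on $G$ the unit cubes around the sites of $\Gamma_{0,[n\theta]}$ lie in $\mL_{n\theta}(Cs(n))$. By \eqref{fill} this set has volume at least $n^{-o(1)}|D(n)|$. Finally, convexity gives $\mL_{n\theta}(Ku)\subset K\mL_{n\theta}(u)$ for $K\geq1$.
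\end{proof}

\subsection{Proof of Theorem \ref{main}(i) and (ii)}
Fix $b$ tangent at $\theta$ and a small $\delta$, and let $D=D_b(n)$. By Lemma \ref{ident} we may replace $1/V_\theta(n)$ by $n/|D|$. Since $|D|\leq Cn^d$, events of probability $O(n^{-10d})$ can be ignored.

Let $u,v$ be as in (i), so that $N_b(v-u)\leq C$. If $0\in\Gamma_{uv}$, choose sites $x,y$ of $\Gamma_{uv}$ on either side of $0$ with $n-1\leq|x|,|y|\leq n$. On $G_n^*$, \eqref{localbd} makes $0$ a $3\delta$--highway site. Proposition \ref{highway} gives the upper bound. On the other hand, on $G$ the geodesic $\Gamma_{0,[4n\theta]}$ has at least $cn$ sites with $n\leq|z|\leq2n$, all in $CD$. So some such $z$ is visited with probability at least $cn/|D|$. Translating by $-z$ gives the lower bound.

For (ii), suppose $G_n^*$ holds and $(v_0,v_1,\dots)$ is a $\theta$--ray through $0$ with $|v_0|\geq n$. Choose $x,y$ on it as before. Let $b_k$ be tangent at $v_k-v_0$. Along a subsequence $b_k\to b'$, where $b'$ is tangent at $\theta$. The definition of $s_b$ gives $|s_{b_k}(n)-s_{b'}(n)|\leq n\|b_k-b'\|$, so \eqref{localbd} passes from $b_k$ to $b'$. By Lemma \ref{ident}, $s_{b'}(n)\leq n^{o(1)}s_b(n)$. Since $N_b(\theta)=N_{b'}(\theta)=0$, Lemma \ref{engulf} gives $N_b(y-x)\leq n^{5\delta}s_b(n)$. Thus $0$ is a $5\delta$--highway site for the deterministic functional $b$, and \eqref{raybd} follows.

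The entry points counted by $\bar\rho_\theta(n)$ lie in a slab of bounded thickness, at distance at least $cn$ from the start of their rays. By \eqref{sqrt}, $|D_b(cn)|\geq c'|D|$. So \eqref{raybd}, applied at distance $cn$, bounds $\bar\rho_\theta(n)$.

Almost surely, $G_n^*$ holds for all large dyadic $n$. On this event let $\theta$ be exposed, with $b$ tangent only at $\theta$, and take a subsequential limit of $\Gamma_{0,[k\theta]}$ as $k\to\infty$. By \eqref{localbd} and \eqref{sqrt}, its sites satisfy $N_b(y)=o(|y|)$, so it is a $\theta$--ray. By translation invariance such rays exist from every site. On $G_{2n}^*$, this ray has at least $cn$ sites with $n\leq|y|\leq2n$, all in $Cn^{3\delta}D$. Taking expectations gives the lower bound in \eqref{raybd}. \qed

\subsection{Proof of Theorem \ref{main}(iii)}
We use a packing of the dual unit ball by sets resembling Macbeath regions. Drop $n$ from the notation $s_b(n)$, $D_b(n)$, and let $\|z\|_b=N_b(z)+s_b|z|/n$. Then
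\[ \{\|z\|_b\leq s_b\}\subset D_b\subset\{\|z\|_b\leq2s_b\}. \]
Let $\mM_b$ be the set of linear functionals $(1-s_b/n)b+\lambda$ with $|\lambda|\leq c_0s_b$ on $D_b$. Such $\lambda$ satisfy $|\lambda(z)|\leq c_0\|z\|_b$. So if $c_0$ is small, $g-\varphi$ is comparable to $\|\cdot\|_b$ for every $\varphi\in\mM_b$. In particular $1-\max_{g(z)=1}\varphi(z)$ is comparable to $s_b/n$. This has two consequences.
\begin{itemize}
\item If $\mM_b$ meets $\mM_{b'}$, then $s_b$ and $s_{b'}$ are comparable, and $D_b\subset CD_{b'}$.
\item All $\mM_b$ with $u\leq s_b\leq2u$ lie in a shell of volume $Cu/n$ in the dual unit ball.
\end{itemize}
By John's theorem, the product of the volumes of a symmetric convex body and its polar is bounded below. Since $|D_b-D_b|\leq C|D_b|$, this gives $|\mM_b|\geq cs_b^d/|D_b|$.

Choose a maximal family $\{b_i\}$ for which the sets $\mM_{b_i}$ are disjoint. Suppose $0\in\Gamma_{xy}$ with $n-1\leq|x|,|y|\leq n$, and let $b$ be tangent at $y-x$. Then $y-x\in2D_b\subset CD_{b_i}$ for some $i$, so $0$ is a highway site for $b_i$. Use Proposition \ref{highway}, and group the $s_{b_i}$ dyadically. The probability in (iii) is at most
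\[ n^{o(1)}\sum_i\frac n{|D_{b_i}|}\leq n^{o(1)}\sum_i\frac{n|\mM_{b_i}|}{s_{b_i}^d}\leq\frac{n^{o(1)}}{\min_is_{b_i}^{d-1}}. \]
Lemma \ref{ident} gives the stated bound. The bound on $\bar\rho_J(n)$ follows as for $\bar\rho_\theta(n)$. \qed

\subsection{Proof of Theorem \ref{explicit}}
The first assertion comes from a version of the Wehr--Aizenman inequality \cite{WA}, used as in \cite{LNP}, \cite{DEP2}. Let $s=s_b(n)$, $D=D_b(n)$ and $p=|D|^{-1/2}$. Independently with probability $p$, replace the time of each bond meeting $CD$ by its minimum with an independent copy. The density of the new law has second moment at most $(1+p^2)^{C|D|}\leq C$. So with probability $1-o(1)$ both configurations lie in $G$, and then their values of $T(0,[ny_b])$ differ by at most $Cs$.

On $G$, the original geodesic to $[ny_b]$ lies in $CD$ and has at least $cn$ heavy bonds. Each is lowered by at least $\eta$ with probability at least $cp$. So either $np\leq C$, or the passage time drops by $cnp$ with probability at least $1/2$. In both cases $s\geq cn|D|^{-1/2}$. Also $D$ contains the point $cny_b$ and a ball of radius $cs$ about $0$, so $|D|\geq cns^{d-1}$. These inequalities give $|D|\geq cn^{2d/(d+1)}$, and Lemma \ref{ident} proves the first assertion.

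Under \eqref{onesided}, the set $\mL_{n\theta}(\sigma_\theta(n))$ contains all points $t\theta+z$ with $n/3\leq t\leq2n/3$ and $|z|\leq c_\theta(n\sigma_\theta(n))^{1/2}$. This proves the second assertion. By Alexandrov's theorem, the convex function $g$ has a second order Taylor expansion at almost every point. By homogeneity this holds at almost every $\theta\in S^{d-1}$, and since $g$ is Lipschitz it implies \eqref{onesided}. \qed

\appendix
\section{Proofs of the basic estimates}

\subsection{Proof of Lemma \ref{halving}}
Let $p(x,t)=P(T(0,x)\leq t)$. We may assume $|x|$ is large. We claim that for some constant $A$,
\begin{equation}\label{double}
p(2x,2t)\leq|x|^Ap(x,t+A)^2+e^{-|x|}\qquad\text{for }t\leq2g(x).
\end{equation}
By \eqref{heavy}, we need only consider a geodesic to $2x$ with at most $C|x|$ bonds. The Hobby--Rice theorem \cite{HR} says that, given $k$ integrable functions on an interval, one can make at most $k$ cuts and sort the pieces into two classes, so that each class carries half of each integral. Apply it to the derivatives of the $d$ coordinates and of the elapsed time along the geodesic, and delete the bonds which are cut.

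We obtain at most $d+2$ bond-disjoint paths, with displacements $x_j$ and with times rounded up to integers $t_j$. In each class, $|\sum x_j-x|\leq C$ and $\sum t_j\leq t+C$. There are at most $|x|^C$ choices for the endpoints, classes and $t_j$. By the BK inequality, each choice has probability at most $\prod_jp(x_j,t_j)$. Placing the paths of one class end to end and using the Harris inequality, we see that the product over that class is at most $2p(x,t+C)$. This proves \eqref{double}.

By \eqref{double}, $p(2x,2t)\geq|2x|^{-2A}$ implies $p(x,t+A)\geq|x|^{-2A}$. For large $k$ we have $p(2^kx,2^k(g(x)+1))\geq1/2$, by the subadditive ergodic theorem. Iterate downward from there. The time at $2^jx$ is at most $2^j(g(x)+1)+2A\leq2g(2^jx)$, and we end with $p(x,g(x)+1+2A)\geq|x|^{-2A}$. \qed

\subsection{Proof of Lemma \ref{extrap}}
By dominated convergence, we may replace $T(0,x)$ by the minimal time $F$ among paths in a large finite box. Let $\Gamma$ be the minimizing path, and number the bonds of the box. By continuity we may assume $t\neq0$. Let $Q$ have density proportional to $e^{-tF}$, and let $H(\cdot)$ denote relative entropy with respect to $P$. Then
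\begin{equation}\label{ent}
H(Q)=t^2\Phi'(t),\qquad-E_QF=\Phi(t)+t\Phi'(t).
\end{equation}
In particular $\Phi'\geq0$. By B there is $\kappa\leq1/2$ such that the intervals $I_j=(a+\kappa^{j+1},a+\kappa^j]$, $j\geq0$, have $\nu(I_j)$ comparable to $\kappa^{\alpha j}$.

Fix a bond $e$ and the times of the earlier bonds. Let $f$ be the conditional $Q$--density of $\tau_e$ with respect to $\nu$. Let $p(z)$ be the conditional $Q$--probability that $e\in\Gamma$, given also $\tau_e=z$. As a function of $z$, $F$ has the form $\min(U+z,U')$. Hence
\[ p(z)=\frac{e^{-tz}E[e^{-tU};z<U'-U]}{e^{-tz}E[e^{-tU};z<U'-U]+E[e^{-tU'};z\geq U'-U]}, \]
with expectations over the later bonds. It follows that $(\log f)'=-tp$ almost everywhere, and that $p(z')\leq e^{|t|(z'-z)}p(z)$ for $z'\geq z$. Put
\[ p_j=p(a+\kappa^j),\qquad w_e=\sum_{j\geq0}\kappa^{(\alpha+2)j}p_j^2,\qquad W=E_Q\sum_ew_e. \]
The ratio $h=f/f(a+1)$ satisfies
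\[ |h-1|\leq C|t|\sum_{k\leq j+1}\kappa^kp_k\ \text{ on }I_j,\qquad|h(z)-1|\leq|t|p_0ze^{2|t|z}\ \text{ for }z>a+1. \]
For small $t$, A1 shows that $\int h\,d\nu$ is bounded above and below, and therefore so is $f$ on $[a,a+1]$. By Young's convolution inequality, $\sum_j\kappa^{\alpha j}(\sum_{k\leq j+1}\kappa^kp_k)^2\leq Cw_e$. Thus $\int(f-1)^2d\nu\leq Ct^2w_e$. Relative entropy is bounded by this integral, so the chain rule and \eqref{ent} give
\begin{equation}\label{phiW}
\Phi'(t)\leq CW.
\end{equation}

We now lower some passage times. Let $0<\gamma\leq1$ and sample $\tau$ from $Q$. Independently for each $e$, if $\tau_e\in I_j$ then with probability $\gamma\kappa^jp_j$ replace it by a sample from $\nu(\cdot\mid I_{j+2})$. The numbers $p_j$ are always computed from the original times. Let $\tilde Q$ be the law of the result. Each replacement lowers the time by at least $\kappa^{j+1}/2$, and $p\geq cp_j$ on $I_j$. Evaluating the new times along the original path $\Gamma$, we get
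\[ E_{\tilde Q}F\leq E_QF-c\gamma W. \]
Given the original and new times of the earlier bonds, the new time of $e$ has a density $\tilde f$. It equals $f$ above $a+1$, and on $I_j$ it satisfies $|\tilde f-f|\leq C\gamma\kappa^j(p_j+p_{j-2})$, where $p_{-1}=p_{-2}=0$. So $\int(\tilde f-1)^2d\nu\leq C(t^2+\gamma^2)w_e$. By convexity, conditioning only on the new times does not increase the expected relative entropy. Hence $H(\tilde Q)\leq C(t^2+\gamma^2)W$.

The Gibbs variational inequality, with \eqref{ent} and \eqref{phiW}, now gives
\[ \Phi(\beta)\geq-E_{\tilde Q}F-\frac{H(\tilde Q)}\beta\geq\Phi(t)+\Big(c\gamma-C|t|-\frac{C(t^2+\gamma^2)}\beta\Big)W. \]
Take $\gamma$ to be a small multiple of $\beta$, and $|t|$ at most a still smaller multiple. Then $\Phi(\beta)-\Phi(t)\geq c\beta W$, and \eqref{phiW} completes the proof. \qed

\end{document}
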